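\documentclass[a4paper]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\bigskip}
\numberwithin{equation}{section}

\begin{document}
\title{Quantization of blow-up masses for Toda systems\\ with an arbitrary symmetrizable Cartan matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove mass quantization for planar Toda systems of every type. Let $(a_{ij})$ be a symmetrizable generalized Cartan matrix, and consider a sequence of solutions of
\[
\Delta u_i+\sum_{j}a_{ij}h_je^{u_j}=4\pi\gamma_i\delta_0,\qquad \gamma_i>-1,
\]
in a disc, with bounded masses and uniformly convergent positive coefficients. We show that the vector of local masses, divided by $4\pi$, is an integer vector plus a point of one explicit Weyl group orbit. Without a source, every local mass is a multiple of $4\pi$. No boundary condition is imposed, and the coefficients need not be differentiable. As a consequence, the mean field Toda system on a closed surface satisfies a priori estimates off an explicit countable set of parameters. This covers the types $D_n$, $E_6$, $E_7$, $E_8$, all affine types, and all symmetrizable indefinite types.
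\end{abstract}

\section{Introduction}
In 1991 H. Brezis and F. Merle \cite{BM} showed that solutions of $\Delta u+he^u=0$ with bounded mass can blow up only at finitely many points of a planar domain. Li and Shafrir \cite{LS} then proved that the mass concentrating at such a point is a multiple of $8\pi$, as soon as the coefficients converge uniformly. The analogue of this equation for several unknowns is the Toda system
\begin{equation}
\Delta u_i+\sum_{j=1}^n a_{ij}h_je^{u_j}=4\pi\gamma_i\delta_0\quad\text{in }B_1\subset\mathbb C,\qquad 1\le i\le n. \label{1.1}
\end{equation}
Here $h_j>0$, $\gamma_i>-1$, and $u_i-\gamma_i\log|z|^2$ is locally bounded. The matrix $A=(a_{ij})$ is a \textbf{symmetrizable generalized Cartan matrix}: $a_{ii}=2$, the other entries are nonpositive integers, and $d_ia_{ij}=d_ja_{ji}$ for some $d_i>0$. Cartan matrices of simple Lie algebras arise from holomorphic curves and from non-abelian gauge theory. Affine ones give the sinh-Gordon and Tzitz\'eica equations of surface theory; see \cite{DZ}.

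For a sequence $u^k$ of solutions with coefficients $h^k$, put
\[
m_i^k=\frac1{4\pi}h_i^ke^{u_i^k}\,\mathrm dx .
\]
If these measures converge weakly to $m_i$, the vector $\sigma=(m_i(\{0\}))_{i=1}^n$ is called the \textbf{local mass}. Its possible values decide for which parameters the system has a priori estimates.

The local mass has been studied one type at a time. Jost, Lin and Wang \cite{JLW} treated $A_2$ without sources, and Lin, Wei, Yang and Zhang \cite{LWYZ} treated rank two with sources. Lin, Yang and Zhong \cite{LYZ} proved for $A_n$, $B_n$, $C_n$ and $G_2$ that $\sigma$ is given by an element of the Weyl group up to integers. Karmakar, Lin and Nie \cite{KLN} added $D_4$ and $F_4$. As a step toward the remaining simple Lie algebras, the total masses of entire solutions with one source were computed in \cite{KLNW}.

Among affine systems, results are known for $A_1^{(1)}$ \cite{JWYZ}, $A_2^{(2)}$ \cite{JY}, $B_2^{(1)}$ \cite{CWYZ}, and the series $A$ and $C^t$ \cite{CNY}. To our knowledge the types $D_n$ with $n\ge5$, $E_6$, $E_7$, $E_8$ and the other affine types have remained open. Moreover, the works on systems assume as a rule that the coefficients are smooth and that the solutions have bounded oscillation on $\partial B_1$. Neither assumption occurs in \cite{LS}.

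We treat all types at once, under hypotheses as weak as those of Li and Shafrir. For $\sigma\in\mathbb R^n$ put
\begin{equation}
\nu_i(\sigma)=1+\gamma_i-\sum_ja_{ij}\sigma_j,\qquad s_i\cdot\sigma=\sigma+\nu_i(\sigma)e_i, \label{1.2}
\end{equation}
where $e_i$ is the $i$th coordinate vector. The affine reflections $s_i$ generate an action of the Weyl group $W$ of $A$. Define
\[
\mathcal S_\gamma=W\cdot0+\mathbb Z^n .
\]
This set is $W$-invariant, since the linear part of each $s_i$ preserves $\mathbb Z^n$. The main result is the following.

\begin{theorem}\label{t1}
Let $A$ be a symmetrizable generalized Cartan matrix. Let $u^k$ solve \eqref{1.1} with coefficients $h_i^k$ that converge locally uniformly to continuous positive functions, and assume that $\sup_km_i^k(B_1)<\infty$ for every $i$. Then the local mass of any subsequence along which the $m_i^k$ converge belongs to $\mathcal S_\gamma$. In particular, if the $\gamma_i$ are integers, then so are the $\sigma_i$.
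\end{theorem}

Now let $M$ be a closed surface of area one, with Green function $G$ given by $\Delta G(\cdot,p)=\delta_p-1$ and $\int_MG(\cdot,p)=0$. Let $h_i\in C^1(M)$ be positive, let $S\subset M$ be finite, and let $\gamma_{p,i}>-1$. The mean field Toda system is
\begin{equation}
\Delta u_i+\sum_ja_{ij}\rho_j\left(\frac{h_je^{u_j}}{\int_Mh_je^{u_j}}-1\right)=4\pi\sum_{p\in S}\gamma_{p,i}(\delta_p-1). \label{1.3}
\end{equation}
Let $\Gamma_i$ be the set of numbers $4\pi(l+\sum_{p\in S}\sigma_{p,i})$ with $l\in\mathbb Z$ and $\sigma_p\in\mathcal S_{\gamma_p}$. It is countable. It is discrete if $W$ is finite or the strengths are rational, and it is $4\pi\mathbb Z$ if $S$ is empty.

\begin{theorem}\label{t2}
Let $\rho$ range over a compact subset of $\prod_i\bigl((0,\infty)\setminus\Gamma_i\bigr)$. Then for all solutions of \eqref{1.3} with mean zero, the functions $u_i-4\pi\sum_p\gamma_{p,i}G(\cdot,p)$ are uniformly bounded on $M$.
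\end{theorem}

The integers in these theorems come from the tau functions. After the substitution $\Delta v_i=h_ie^{u_i}$, a Toda system with constant coefficients and no source takes locally the form
\begin{equation}
\partial\bar\partial v_j=|T_j|^2e^{-(Av)_j},\qquad T_j\text{ holomorphic}, \label{1.4}
\end{equation}
and its \textbf{tau functions} are $\tau_i=e^{v_i}$. In the next theorem $A$ may be infinite, provided that each row has finitely many nonzero entries.

\begin{theorem}\label{t3}
Let $v$ be a real $C^2$ solution of \eqref{1.4} in a disc or in the plane. For every $i$ there is a holomorphic map $\Phi_i$ from that domain to $\ell^2$ such that
\[
\tau_i(z)=\|\Phi_i(z)\|^2 .
\]
Consequently, let $v^k$ be solutions with arbitrary $T_j^k$, and suppose that for one index $i$ the measures $\frac1{4\pi}\Delta v_i^k$ converge weakly to a Radon measure. Then every atom of this measure has integer mass.
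\end{theorem}

The idea of the proof is taken from Zhang \cite{SZ}, who showed that the tau function of any global solution of the infinite Toda lattice is the Laplace transform of a positive measure. He writes its derivatives at a point as a Gram matrix by means of compound matrices, and deduces analyticity and the representation from this positivity alone. We carry out that scheme in two variables, with highest weight modules in place of compound matrices. As in \cite{SZ}, nothing is assumed about the other components. For simple Lie algebras the representation is classical \cite{LeS}, and the passage from a positive analytic kernel to a holomorphic curve is due to Calabi \cite{EC}.

Three further ideas are borrowed. At a source we use the monodromy of a flat connection, as was done in \cite{JW,LWYZ,LYZ} for particular types. We obtain Pohozaev identities by symmetrizing a double integral, as in \cite{OS}. The proof of Theorem \ref{t2} uses the vanishing of one residual mass, as in \cite{BaM}.

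Section 2 contains the algebraic and potential-theoretic tools. Section 3 proves Theorem \ref{t3} and computes the masses of rescaled limits. In Section 4 we show that no mass is lost between scales, and prove Theorems \ref{t1} and \ref{t2}.

For $n=1$ and $\gamma=0$, Theorem \ref{t1} is the theorem of Li and Shafrir. The term $\mathbb Z^n$ cannot be omitted even in that case \cite{XC}. Boundary conditions and smooth coefficients restrict the integers further. We do not determine which of them occur under such additional hypotheses.

\subsection*{Index convention}
Indices $i,j$ label components, and $k$ labels the terms of a sequence. We write $\mathrm i=\sqrt{-1}$. Inequalities between vectors are componentwise, and $|\sigma|=\sum_i|\sigma_i|$. The disc $B_r(z)$ is open, $B_r=B_r(0)$, and $\Delta=4\partial\bar\partial$. The \emph{potential} of a finite positive measure $\lambda$ with bounded support is $\int\log|z-y|^2\lambda(\mathrm dy)$, so its Laplacian is $4\pi\lambda$. Subsequences are not relabelled.

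\section{Preliminaries}
\subsection{Cartan matrices}
Put $Q(x)=\sum_{i,j}d_ia_{ij}x_ix_j$. A set $J$ of indices is of \emph{finite type} if $Q$ is positive definite on $\mathbb R^J$. In that case $(a_{ij})_{i,j\in J}$ is the Cartan matrix of a semisimple Lie algebra \cite[Chapter 4]{VK}.

\begin{lemma}\label{l4}
Let $\sigma\ge0$, and suppose that $\nu_i(\sigma)\le0$ for all $i\in J$. Then $J$ is of finite type. Moreover, the numbers $\xi_i=d_i\sigma_i$, $i\in J$, are positive and satisfy $\sum_{i\in J}\xi_ia_{ij}>0$ for $j\in J$.
\end{lemma}

\begin{proof}
For $i\in J$ we have $\theta_i:=\sum_{j\in J}a_{ij}\sigma_j\ge1+\gamma_i>0$. Hence $\sigma_i>0$, and $\sum_{i\in J}\xi_ia_{ij}=d_j\theta_j>0$. For $x\in\mathbb R^J$,
\[
Q(x)=\sum_{i\in J}\frac{d_i\theta_i}{\sigma_i}x_i^2+\frac12\sum_{\substack{i,j\in J\\ i\ne j}}d_i|a_{ij}|\sigma_i\sigma_j\left(\frac{x_i}{\sigma_i}-\frac{x_j}{\sigma_j}\right)^2,
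\]
which is positive unless $x=0$.
\end{proof}

We use the unitarity of integrable highest weight modules \cite[Theorem 11.7]{VK} in the following form. For each $i$ there is an inner product space $V=\bigoplus_{N\ge0}V_N$, with finite-dimensional summands and a unit vector $\Omega$ spanning $V_0$. It carries operators $E_j,F_j,H_j$ of degrees $-1,1,0$ such that
\begin{equation}
\begin{gathered}
[H_l,H_j]=0,\qquad [H_l,F_j]=-a_{jl}F_j,\qquad [E_j,F_l]=\delta_{jl}H_j,\\
E_j=F_j^*,\qquad H_j=H_j^*,\qquad E_j\Omega=0,\qquad H_j\Omega=\delta_{ij}\Omega .
\end{gathered} \label{2.1}
\end{equation}
In type $A_n$ this is $\bigwedge^i\mathbb C^{n+1}$, and the operators are additive compound matrices.

If $A$ is infinite, we take the union of the modules attached to the finite index sets containing $i$. On $V_N$ the operators $E_j,F_j,H_j$ vanish when $j$ has distance greater than $N+1$ from $i$ in the Dynkin diagram. Thus $V_N$ is still finite-dimensional, and every sum over $j$ acts on it as a finite sum.

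\subsection{Logarithmic potentials}
Let $v$ be the potential of a measure $\lambda$ of mass $t>0$. Jensen's inequality gives
\begin{equation}
e^{-qv(z)}\le\frac1t\int|z-y|^{-2qt}\lambda(\mathrm dy),\qquad q>0. \label{2.2}
\end{equation}
Hence $e^{-qv}$ is bounded in $L^1_{\rm loc}$ when $qt\le1/2$. In particular, near a point where $\lambda$ has no atom, every power of $e^{-v}$ is integrable. We also recall that the mean of $v$ over $|z-p|=r$ is $(\lambda(\{p\})+o(1))\log r^2$ as $r\to0$.

From now on, constants $C$ depend only on $A$, $\gamma$ and a number $C_0$ such that
\begin{equation}
C_0^{-1}\le h_i\le C_0,\qquad |m(B_1)|\le C_0 . \label{2.3}
\end{equation}

\begin{lemma}\label{l5}
Let $u$ satisfy \eqref{1.1} and \eqref{2.3}, and let $v_j$ be the potential of $m_j$. Then
\begin{equation}
u_i=\gamma_i\log|z|^2-(Av)_i+\psi_i, \label{2.4}
\end{equation}
where $\psi_i$ is harmonic and $\psi_i\le C$ on $B_{3/4}$. If $\gamma=0$ and $m_i(B_1)\le1/8$, then $u_i\le C$ on $B_{1/2}$.
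\end{lemma}

\begin{proof}
The function $\psi_i$ defined by \eqref{2.4} is harmonic by \eqref{1.1}. We have $v_j\le C$ on $B_1$, $\|v_j\|_{L^1(B_1)}\le C$ and $u_i^+\le e^{u_i}$. Thus $\int_{B_1}\psi_i^+\le C$, and the mean value property bounds $\psi_i$ from above on $B_{3/4}$.

Let $\gamma=0$. Since $a_{ij}\le0$ for $j\ne i$, we get $e^{u_i}\le Ce^{-2v_i}$ on $B_{3/4}$. If $m_i(B_1)\le1/8$, then \eqref{2.2} with $q=4$ bounds $e^{u_i}$ in $L^2(B_{3/4})$. Therefore $v_i\ge-C$ on $B_{1/2}$, and $u_i\le C$ there.
\end{proof}

The radial derivative of the potential $v$ of $\lambda$ is given by
\begin{equation}
\tfrac12z\cdot\nabla v(z)=\int K(z,y)\lambda(\mathrm dy),\qquad K(z,y)=\operatorname{Re}\frac z{z-y}. \label{2.5}
\end{equation}
Note that $K(z,y)+K(y,z)=1$. If $\lambda$ has mass $t\le1/4$ and density at most $C|y|^{-2}$, then
\begin{equation}
\int|K(z,y)|\lambda(\mathrm dy)\le C'\sqrt t,\qquad z\ne0. \label{2.6}
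\end{equation}
Indeed, use the density bound where $|z-y|\le\sqrt t\,|z|$, and $|K|\le t^{-1/2}$ elsewhere.

\subsection{Rescaling}
A sequence of solutions of \eqref{1.1} is \emph{admissible} if it satisfies \eqref{2.3}, the measures $m^k$ converge weakly, and $h_i^k(z_k)\to1$ whenever $z_k\to0$. After a dilation and the addition of constants to the $u_i^k$, the subsequence in Theorem \ref{t1} is admissible.

Let $r_k\to0$. The functions $u^k(r_kz)+2\log r_k$ solve \eqref{1.1} on discs that exhaust $\mathbb C$, with coefficients tending to $1$ locally uniformly. Along a subsequence their measures converge vaguely to a finite vector measure $\hat m$ on $\mathbb C$. We call $\hat m$ a \emph{blow-up limit} at scale $r_k$. By restriction to a small disc around $p$, the vector $\hat m(\{p\})$ is itself the local mass of an admissible sequence with the same $C_0$. That sequence has no source if $p\ne0$ or $\gamma=0$.

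Radii $R_k\to0$ are \emph{quiet with value} $\sigma$ if
\[
m^k(B_{LR_k})\longrightarrow\sigma\qquad\text{for every }L>0 .
\]
The local mass is the value of quiet radii: let $R_k\to0$ slowly enough. If $\hat m$ is a blow-up limit at scale $r_k$ and $L_k\to\infty$ slowly enough, then $L_kr_k$ and $r_k/L_k$ are quiet with values $\hat m(\mathbb C)$ and $\hat m(\{0\})$.

\section{Positivity of tau functions and masses of blow-up limits}
In this section we first prove Theorem \ref{t3}. We then use it to relate the total mass of a blow-up limit to its atoms.

Let $v$ solve \eqref{1.4}. It is smooth by elliptic regularity. Fix $i$, let $V$ be the module in \eqref{2.1}, and put
\[
\beta_j=T_je^{-(Av)_j/2},\qquad \phi=\frac12\sum_jv_jH_j,\qquad U=\partial\phi+\sum_j\beta_jF_j .
\]
By \eqref{2.1},
\begin{equation}
\bar\partial U+\partial U^*+[U,U^*]=2\partial\bar\partial\phi-\sum_j|\beta_j|^2H_j+X+X^*, \label{3.1}
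\end{equation}
where $X=\sum_j(\bar\partial\beta_jF_j-\beta_j[\bar\partial\phi,F_j])$. Here $X=0$ because $T_j$ is holomorphic, and the remaining terms cancel by \eqref{1.4}. Hence the operators $\mathcal D=\partial+U$ and $\overline{\mathcal D}=\bar\partial-U^*$ commute.

With the inner product linear in its first argument, we have
\[
\partial\langle s,t\rangle=\langle\mathcal Ds,t\rangle+\langle s,\overline{\mathcal D}t\rangle,\qquad
\bar\partial\langle s,t\rangle=\langle\overline{\mathcal D}s,t\rangle+\langle s,\mathcal Dt\rangle .
\]
The section $s=e^{v_i/2}\Omega$ satisfies $\|s\|^2=\tau_i$ and $\overline{\mathcal D}s=0$. Therefore $\overline{\mathcal D}\mathcal D^ps=0$ for all $p$, and
\begin{equation}
\partial^p\bar\partial^q\tau_i=\langle\mathcal D^ps,\mathcal D^qs\rangle . \label{3.2}
\end{equation}
All of this is finite linear algebra, since $\mathcal D^ps$ takes values in $V_0\oplus\dots\oplus V_p$. By \eqref{3.2}, the derivatives of $\tau_i$ at any point form a Gram matrix. The next lemma is a planar form of the Bernstein--Widder theorem on exponentially convex functions used in \cite{SZ}.

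\begin{lemma}\label{l6}
Let $0<R\le\infty$ and $\tau\in C^\infty(B_R)$. Suppose that the matrix $[\partial^p\bar\partial^q\tau(z)]_{p,q=0}^N$ is positive semidefinite for all $z$ and $N$. Then $\tau=\|\Phi\|^2$ for a holomorphic map $\Phi:B_R\to\ell^2$.
\end{lemma}

\begin{proof}
Let $M_r[\tau]$ be the mean of $\tau$ over the circle of radius $r$ about $z$. Then
\[
M_r[\tau]=\tau(z)+4\int_0^rt\log(r/t)\,M_t[\partial\bar\partial\tau]\,\mathrm dt .
\]
We iterate this identity. Since $(\partial\bar\partial)^p\tau\ge0$ for all $p$, the remainder is nonnegative, and
\begin{equation}
\sum_{p=0}^N\frac{r^{2p}}{(p!)^2}\,\partial^p\bar\partial^p\tau(z)\le M_r[\tau]. \label{3.3}
\end{equation}
The $2\times2$ principal minors now give
\[
|\partial^p\bar\partial^q\tau(z)|\le p!\,q!\,r^{-p-q}M_r[\tau].
\]
This bound is locally uniform in $z$, so $\tau$ is real analytic.

The matrix $c_{pq}=\partial^p\bar\partial^q\tau(0)/(p!\,q!)$ is positive semidefinite. Hence $c_{pq}=\langle\eta_p,\eta_q\rangle$ for some vectors $\eta_p\in\ell^2$. By \eqref{3.3} at $z=0$, the series $\Phi(z)=\sum_p\eta_pz^p$ converges in $B_R$. The analytic functions $\tau$ and $\|\Phi\|^2$ have the same Taylor series at $0$, so they are equal.
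\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
The representation follows from \eqref{3.2} and Lemma \ref{l6}.

For the second assertion, translate the given point to $0$. Choose a relatively compact disc $B_R$ whose boundary has limit measure zero. Let $\tilde v^k$ be the potential of $\frac1{4\pi}\Delta v_i^k$ restricted to $B_R$. The difference $v_i^k-\tilde v^k$ is harmonic in $B_R$, hence of the form $\log|g^k|^2$ with $g^k$ holomorphic and nonvanishing. So $e^{\tilde v^k}=\|\Phi_i^k/g^k\|^2$, and these functions are uniformly bounded on $B_R$.

By Cauchy's estimate, their Taylor coefficients form positive semidefinite matrices with entries bounded by a constant times $R^{-p-q}$. Along a subsequence, therefore, $e^{\tilde v^k}\to\|\Phi\|^2$ locally uniformly for some holomorphic $\Phi$. Also $\tilde v^k$ converges in $L^1$ to the potential of the limit measure. This potential thus equals $\log\|\Phi\|^2$ almost everywhere. Hence $\Phi\not\equiv0$, and the mass of the atom at $0$ is the order of vanishing of $\Phi$.
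\end{proof}

For the rest of this section, $\hat m$ is a blow-up limit of an admissible sequence. We write
\[
\sigma(p)=\hat m(\{p\}),\qquad\sigma(\infty)=\hat m(\mathbb C),\qquad P=\{0\}\cup\{p\in\mathbb C:|\sigma(p)|\ge1/8\}.
\]
The set $P$ is finite. Define
\[
v_j(z)=\int\log\frac{|z-y|^2}{1+|y|^2}\,\hat m_j(\mathrm dy).
\]

\begin{lemma}\label{l7}
There are constants $c_i\ge0$ such that
\begin{equation}
\Delta v_i=c_i|z|^{2\gamma_i}e^{-(Av)_i}\qquad\text{on }\mathbb C\setminus P. \label{3.4}
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l5}, the rescaled densities are locally uniformly bounded off $P$. Take $R$ with $\hat m(\partial B_R)=0$, and apply \eqref{2.4} to the rescaled solutions on $B_R$. The potentials converge locally uniformly on $B_{R/2}\setminus P$, and their limits differ from the $v_j$ by functions harmonic in $B_R$.

The harmonic terms in \eqref{2.4} are bounded above. By Harnack's principle, along a subsequence each of them tends locally uniformly to a harmonic function or to $-\infty$. Since $R$ can be arbitrarily large, either $\hat m_i=0$ off $P$, or
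\[
\Delta v_i=|z|^{2\gamma_i}e^{-(Av)_i+\psi_i}\qquad\text{on }\mathbb C\setminus P
\]
with $\psi_i$ harmonic on $\mathbb C$.

We have $v_j\le C\log(1+|z|^2)$, and the means of $v_j$ over $B_R$ increase with $R$. Hence $\int_{B_R}|v_j|=O(R^2\log R)$. As $\hat m_i$ is finite, it follows that $\int_{B_R}\psi_i^+=O(R^2\log R)$. So $\psi_i$ is constant.
\end{proof}

Put $I=\{i:c_i>0\}$. Near $p\in P$ we use the coordinate $\zeta=z-p$ and write $v_j=\sigma_j(p)\log|\zeta|^2+\tilde v_j$. Near $p=\infty$ we use $\zeta=1/z$ and write $v_j=\sigma_j(\infty)\log|z|^2+\tilde v_j$. In both cases $\tilde v_j$ is subharmonic near $\zeta=0$, and its Riesz measure has no atom. By \eqref{3.4}, the density $f_i$ of this measure vanishes for $i\notin I$, while
\begin{equation}
f_i=|\zeta|^{2\kappa_i-2}e^{-(A\tilde v)_i+O(1)},\qquad i\in I. \label{3.5}
\end{equation}
The exponents are
\[
\kappa_i=\begin{cases}\nu_i(\sigma(0)),&p=0,\\ 1-(A\sigma(p))_i,&p\in P\setminus\{0\},\\ -\nu_i(\sigma(\infty)),&p=\infty.\end{cases}
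\]

\begin{lemma}\label{l8}
At each $p\in P\cup\{\infty\}$ we have $\kappa_i>0$ for all $i\in I$. The functions $\tilde v_j$ are continuous at $\zeta=0$, and $|\zeta||\nabla\tilde v_j|\to0$ as $\zeta\to0$.
\end{lemma}

\begin{proof}
The means of $\tilde v_j$ over $|\zeta|=r$ are $o(\log(1/r))$. Since $f_i$ is integrable, Jensen's inequality on circles and \eqref{3.5} give $\kappa_i\ge0$.

Suppose that $\kappa_i>0$. Then $f_i$ is bounded by a multiple of $|\zeta|^{2\kappa_i-2}e^{-2\tilde v_i}$. By \eqref{2.2} and H\"older's inequality, $f_i\in L^q$ near $0$ for some $q>1$. Hence $\tilde v_i$ is continuous. For $i\notin I$, the function $\tilde v_i$ is harmonic.

Let $J=\{i\in I:\kappa_i=0\}$, and suppose that $J$ is not empty. Lemma \ref{l4} applies to $\sigma(p)$, with $\gamma$ replaced by $0$ if $p\in P\setminus\{0\}$. With the numbers $\xi_i$ from that lemma, $\sum_{i\in J}\xi_i(A\tilde v)_i$ is bounded above near $0$. Indeed, the $\tilde v_j$ with $j\in J$ are bounded above and have positive coefficients, and the others are bounded. By \eqref{3.5}, $\max_{i\in J}f_i\ge c|\zeta|^{-2}$ for some $c>0$, which contradicts integrability.

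So $J$ is empty and $f_i=O(|\zeta|^{2\kappa_i-2})$ for $i\in I$. The gradient estimate follows by differentiating the potential.
\end{proof}

\begin{lemma}\label{l9}
If $\gamma=0$ and $\sigma(p)\in\mathbb Z^n$ for all $p\in P$, then $\sigma(\infty)\in\mathbb Z^n$.
\end{lemma}

\begin{proof}
Put
\[
q_j=\prod_{p\in P}(z-p)^{\sigma_j(p)},\qquad v_j^\circ=v_j-\log|q_j|^2,\qquad T_i=\tfrac12\sqrt{c_i}\prod_jq_j^{-a_{ij}} .
\]
For $i\in I$ the order of $T_i$ at $p$ is the integer $\kappa_i-1$, which is nonnegative by Lemma \ref{l8}. Thus all the $T_i$ are polynomials. By the same lemma $v^\circ$ is continuous on $\mathbb C$. It solves \eqref{1.4} in the sense of distributions, and is therefore smooth.

Theorem \ref{t3} gives $e^{v_i}=\|q_i\Phi_i\|^2$ with $\Phi_i$ entire. By Lemma \ref{l8}, this function is comparable to $|z|^{2\sigma_i(\infty)}$ at infinity. Hence $q_i\Phi_i$ is a vector polynomial, and $\sigma_i(\infty)$ is its degree.
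\end{proof}

When the origin carries a source, we also need the monodromy of the connection in \eqref{3.1}.

\begin{lemma}\label{l10}
If $\sigma(p)\in\mathbb Z^n$ for all $p\in P\setminus\{0\}$, then $\sigma(\infty)\in W\cdot\sigma(0)+\mathbb Z^n$.
\end{lemma}

\begin{proof}
Put $\sigma^\circ=\sum_{p\in P}\sigma(p)$, so that $\sigma^\circ\in\sigma(0)+\mathbb Z^n$. The vectors $\sigma(\infty)$ and $\sigma^\circ$ agree outside $I$, and we may assume that $I\neq\emptyset$. By Lemma \ref{l8} at infinity and Lemma \ref{l4}, the set $I$ is of finite type.

Let $E_j,F_j,H_j$, $j\in I$, generate the corresponding semisimple Lie algebra, with the commutation and adjoint relations in \eqref{2.1}. Let $\mathcal G$ be the simply connected compact group whose Lie algebra consists of the skew-adjoint elements. Let $\omega_i$ be the fundamental coweights, defined by $H_j=\sum_{i\in I}a_{ij}\omega_i$. Thus $[\omega_i,F_j]=-\delta_{ij}F_j$.

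On $\mathbb C\setminus P$ put
\[
\beta_i=(\partial\bar\partial v_i)^{1/2},\qquad\phi=-\sum_{i\in I}(\log\beta_i)\,\omega_i,\qquad U=\partial\phi+\sum_{i\in I}\beta_iF_i .
\]
Then $X=0$ in \eqref{3.1}, and \eqref{3.4} gives $2\partial\bar\partial\phi=\sum_{j\in I}\beta_j^2H_j$. So $\mathrm d+U\mathrm dz-U^*\mathrm d\bar z$ is a flat $\mathcal G$-connection.

On the circle $z=p+re^{\mathrm i\theta}$ the connection form is $(\mathrm i\,r\partial_r\phi+O(r\max_i\beta_i))\,\mathrm d\theta$. By Lemma \ref{l8}, as $r\to0$ we have, uniformly in $\theta$,
\[
r\beta_i\longrightarrow0,\qquad r\partial_r\log\beta_i\longrightarrow\delta_{p,0}\gamma_i-(A\sigma(p))_i .
\]
The holonomies of these circles are conjugate to one another, and conjugacy classes in $\mathcal G$ are closed. Hence the monodromy around $p$ is conjugate to
\[
\exp\Bigl(2\pi\mathrm i\sum_{i\in I}\bigl(\delta_{p,0}\gamma_i-(A\sigma(p))_i\bigr)\omega_i\Bigr).
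\]
For $p\ne0$ the coefficients are integers, so this element is central. In the same way, the holonomy of a large circle is conjugate to the above element with coefficients $\gamma_i-(A\sigma(\infty))_i$.

A large circle is homotopic to a product of loops around the points of $P$. Write $\nu(\sigma)=\sum_{i\in I}\nu_i(\sigma)\omega_i$. After multiplying by the central element $\exp(2\pi\mathrm i\sum_i\omega_i)$, we find that $\exp(2\pi\mathrm i\,\nu(\sigma(\infty)))$ and $\exp(2\pi\mathrm i\,\nu(\sigma^\circ))$ are conjugate in $\mathcal G$.

Conjugate elements of a maximal torus are conjugate under the Weyl group. Since $\mathcal G$ is simply connected, the kernel of $\exp(2\pi\mathrm i\,\cdot)$ on the real span of the $H_j$ is $\bigoplus_j\mathbb ZH_j$; see \cite[Chapters IV and V]{BD}. Moreover,
\[
\nu(\sigma+te_j)=\nu(\sigma)-tH_j,\qquad j\in I,
\]
so $\nu$ intertwines the reflections $s_j$ in \eqref{1.2} with the simple reflections of $\mathcal G$. Hence there is a product $w$ of the $s_j$, $j\in I$, such that
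\[
\nu(\sigma(\infty))-\nu(w\cdot\sigma^\circ)\in\bigoplus_{j\in I}\mathbb ZH_j .
\]
The vector $\sigma(\infty)-w\cdot\sigma^\circ$ is supported in $I$, so it has integer entries. Finally, $w\cdot\sigma^\circ\in w\cdot\sigma(0)+\mathbb Z^n$.
\end{proof}

\section{Quantization and compactness}
It remains to pass from one scale to the next. The following lemma says that the mass cannot change by a small amount between two quiet radii. It replaces the $\sup+\inf$ inequality of the scalar theory.

\begin{lemma}\label{l11}
For every $\sigma^*\ge0$ there is $\varepsilon(\sigma^*)\in(0,1/8)$, depending only on $\sigma^*$, $A$, $\gamma$ and $C_0$, with the following property. If an admissible sequence has quiet radii with values $\sigma^*$ and $\sigma$, and $|\sigma-\sigma^*|\le\varepsilon(\sigma^*)$, then $\sigma=\sigma^*$.
\end{lemma}

\begin{proof}
Pass to a subsequence and name the radii so that $r_k\le R_k$. Let $\sigma'$ and $\sigma''$ be their values, one of which is $\sigma^*$. Put $b=\sigma''-\sigma'\ge0$, and assume that $|b|\le\varepsilon<1/8$. We drop the index $k$, use the notation of Lemma \ref{l5}, and set
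\[
\mathcal A=\{r\le|z|\le R\},\qquad\mathcal A'=\{r/2\le|z|\le2R\}.
\]

\medskip\noindent
\textit{1. The potentials.}
Fix $L\ge8$. For large $k$ and $r/L\le|z|\le LR$, the disc $B_{|z|/2}(z)$ omits the origin and has mass less than $1/8$. Lemma \ref{l5}, rescaled to this disc, gives
\begin{equation}
|z|^2e^{u_i(z)}\le C,\qquad r/L\le|z|\le LR, \label{4.1}
\end{equation}
with $C$ independent of $L$.

Let $z\in\mathcal A'$. Then $K(z,y)=1+O(1/L)$ for $|y|\le r/L$, and $K(z,y)=O(1/L)$ for $|y|\ge LR$. The annuli $r/L\le|y|\le r$ and $R\le|y|\le LR$ have mass $o(1)$, so they contribute $o(1)$ to \eqref{2.5} by \eqref{2.6} and \eqref{4.1}. Letting $k\to\infty$ and then $L\to\infty$, we obtain, uniformly on $\mathcal A'$,
\begin{equation}
\tfrac12z\cdot\nabla v_j(z)=\sigma_j'+\int_{\mathcal A}K(z,y)\,m_j(\mathrm dy)+o(1). \label{4.2}
\end{equation}
By \eqref{2.6}, the integral is at most $C\sqrt\varepsilon$ in absolute value for large $k$.

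\medskip\noindent
\textit{2. The harmonic terms.}
Without a boundary condition, $\nabla\psi_i$ need not be bounded. We claim that nevertheless
\begin{equation}
\int_{\mathcal A'}|z|\,|\nabla\psi_i|\,e^{u_i}\,\mathrm dx\longrightarrow0 . \label{4.3}
\end{equation}
Let $C$ be the upper bound for $\psi_i$ in Lemma \ref{l5}, and put $N=C+1-\psi_i(0)\ge1$. Harnack's inequality gives $\psi_i\le C+1-N/5$ and $|\nabla\psi_i|\le C'N$ on $B_{1/2}$.

For $z\in\mathcal A'$ we have $v_i(z)\ge-C\log(1/|z|)$. To see this, use \eqref{4.1} for $|y-z|\le|z|/2$ and the mass bound elsewhere. Hence \eqref{2.4} yields
\[
|z|^2e^{u_i}\le Ce^{-N/5}|z|^{-C_1}\qquad\text{on }\mathcal A'
\]
for some $C_1\ge1$. Take the geometric mean of this bound and \eqref{4.1}, with weights $\theta=1/(2C_1)$ and $1-\theta$. It follows that
\[
|z|\,|\nabla\psi_i|\,e^{u_i}\le CNe^{-\theta N/5}|z|^{-3/2}\le C|z|^{-3/2}.
\]
So the integral in \eqref{4.3} is $O(R^{1/2})$, which proves the claim.

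\medskip\noindent
\textit{3. The Pohozaev identity.}
Let $\chi$ be a cutoff function supported in $\mathcal A'$ and equal to $1$ on $\mathcal A$, with $|z||\nabla\chi|\le C$. The integral of $\operatorname{div}(\chi e^{u_i}z)$ vanishes, and $\mathcal A'\setminus\mathcal A$ has mass $o(1)$. Therefore
\[
\int\chi e^{u_i}\bigl(1+\tfrac12z\cdot\nabla u_i\bigr)\,\mathrm dx=o(1).
\]
Insert \eqref{2.4}, \eqref{4.2} and \eqref{4.3}. The remaining factor in the integrand is bounded, and $h_i\to1$ uniformly on $\mathcal A'$. So we may replace $\chi e^{u_i}\mathrm dx$ by the restriction of $4\pi m_i$ to $\mathcal A$. This gives
\begin{equation}
\nu_i(\sigma')\,b_i=\sum_ja_{ij}\int_{\mathcal A}\int_{\mathcal A}K(z,y)\,m_j(\mathrm dy)\,m_i(\mathrm dz)+o(1). \label{4.4}
\end{equation}

In particular, $|\nu_i(\sigma')|\,b_i\le C\sqrt\varepsilon\,b_i$. Let $J=\{i:\nu_i(\sigma^*)=0\}$. Since $|\sigma'-\sigma^*|\le\varepsilon$, a sufficiently small $\varepsilon$ forces $b_i=0$ for all $i\notin J$.

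Now multiply \eqref{4.4} by $d_i$ and sum over $i$. The matrix $(d_ia_{ij})$ is symmetric and $K(z,y)+K(y,z)=1$. Hence
\[
\sum_id_ib_i\nu_i(\sigma')=\tfrac12Q(b),\qquad\sum_id_ib_i\nu_i(\sigma'')=-\tfrac12Q(b),
\]
where the second identity follows from the first and $\sigma''=\sigma'+b$. One of the left-hand sides vanishes, because $b$ is supported in $J$. So $Q(b)=0$. By Lemma \ref{l4} the set $J$ is of finite type, and therefore $b=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} without a source]
Let $\gamma=0$ and fix $C_0$. Suppose that some admissible sequence has a local mass outside $\mathbb Z^n$, and let $t$ be the infimum of $|\sigma|$ over all such local masses. Let $\varepsilon$ be the least of the numbers $\varepsilon(\sigma^*)$ with $\sigma^*\in\mathbb Z^n$, $\sigma^*\ge0$ and $|\sigma^*|\le C_0$. Choose an admissible sequence with local mass $\sigma\notin\mathbb Z^n$ and $|\sigma|<t+\varepsilon$. By Lemma \ref{l5}, $|\sigma|\ge1/8>\varepsilon$.

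Let $m$ be the weak limit of $m^k$. Choose $\delta<1/4$ such that $|m(B_{2\delta}\setminus\{0\})|<|\sigma|-\varepsilon$. By continuity, for large $k$ there are $r_k>0$ and $|z_k|\le\delta$ with
\begin{equation}
|m^k(B_{r_k}(z_k))|=\max_{|z|\le\delta}|m^k(B_{r_k}(z))|=|\sigma|-\varepsilon . \label{4.5}
\end{equation}
Then $r_k\to0$, and $z_k\to0$ by the choice of $\delta$. Translating by $z_k$ and dilating by a fixed factor preserves admissibility and the local mass. So we may take $z_k$ as the origin.

Let $\hat m$ be a blow-up limit at scale $r_k$. By \eqref{4.5}, each atom of $\hat m$ has norm at most $|\sigma|-\varepsilon<t$. Each atom is a local mass, so it lies in $\mathbb Z^n$. Lemma \ref{l9} gives $\hat m(\mathbb C)\in\mathbb Z^n$.

On the other hand, $\hat m(\mathbb C)\le\sigma$, and $|\hat m(\mathbb C)|\ge|\sigma|-\varepsilon$ by \eqref{4.5}. Both vectors are values of quiet radii. Lemma \ref{l11} with $\sigma^*=\hat m(\mathbb C)$ gives $\sigma=\hat m(\mathbb C)$, a contradiction.
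\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} with a source]
Suppose that $\sigma\ne0$ is the value of quiet radii $R_k$. Put $\varepsilon=\min\{\varepsilon(\sigma),|\sigma|/2\}$. For large $k$ choose $r_k<R_k$ with $|m^k(B_{r_k})|=|\sigma|-\varepsilon$, and let $\hat m$ be a blow-up limit at scale $r_k$. Then
\[
\hat m(\mathbb C)\le\sigma,\qquad|\hat m(\{0\})|\le|\sigma|-\varepsilon\le|\hat m(\mathbb C)| .
\]
Lemma \ref{l11} with $\sigma^*=\sigma$ gives $\hat m(\mathbb C)=\sigma$. The atoms of $\hat m$ away from the origin lie in $\mathbb Z^n$ by the case without a source. Thus Lemma \ref{l10} applies. The vector $\sigma'=\hat m(\{0\})$ is again the value of quiet radii, and
\[
\sigma'\le\sigma,\qquad\sigma'\ne\sigma,\qquad\sigma\in W\cdot\sigma'+\mathbb Z^n .
\]

Starting from the local mass $\sigma^{(0)}$, we repeat this step along nested subsequences. We obtain distinct vectors $\sigma^{(0)}\ge\sigma^{(1)}\ge\cdots\ge0$, which are values of quiet radii $R_k^{(l)}$. If the process reaches $0$, then $\sigma^{(0)}\in\mathcal S_\gamma$ by the invariance of $\mathcal S_\gamma$.

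Otherwise $\sigma^{(l)}$ decreases to a limit $\sigma^*$. Along a diagonal subsequence all the $R_k^{(l)}$ are quiet. If $l(k)\to\infty$ slowly enough, then $R_k^{(l(k))}$ is quiet with value $\sigma^*$. Lemma \ref{l11} now gives $\sigma^{(l)}=\sigma^*$ for all large $l$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $u^k$ solve \eqref{1.3} with parameters $\rho^k\to\rho$, where $\rho_i>0$ and $\rho_i\notin\Gamma_i$ for every $i$. Put
\[
m_i^k=\frac{\rho_i^k}{4\pi}\,\frac{h_ie^{u_i^k}}{\int_Mh_ie^{u_i^k}}\,\mathrm dA,\qquad v_i^k=4\pi\int_MG(\cdot,y)\,m_i^k(\mathrm dy).
\]
The functions in the statement are $-(Av^k)_i$. It therefore suffices to bound $v^k$ along a subsequence. By \eqref{1.3},
\begin{equation}
m_i^k=c_i^k\,h_i\exp\Bigl(4\pi\sum_{p\in S}\gamma_{p,i}G(\cdot,p)-(Av^k)_i\Bigr)\mathrm dA \label{4.6}
\end{equation}
with constants $c_i^k>0$. These constants are bounded by Jensen's inequality, and the $v_j^k$ are bounded above. We may assume that $m^k\to m$ weakly, and that $v^k\to v$ in $L^1$ and almost everywhere.

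Near any point which is not an atom of $m$, every power of $e^{-v_i^k}$ is bounded in $L^1$, by \eqref{2.2}. If $m$ has no atoms, the densities in \eqref{4.6} are thus bounded in $L^q(M)$ for some $q>1$. Then $v^k$ is uniformly bounded, as required.

Suppose that $m$ has an atom $\sigma\ne0$ at $p$. Take an isothermal coordinate centered at $p$ whose unit disc contains no other point of $S$. Let $\gamma=\gamma_p$, or $\gamma=0$ if $p\notin S$. In this chart $4\pi G(z,y)-\log|z-y|^2$ is smooth. So the Lebesgue density $f_i^k$ of $m_i^k$ satisfies
\begin{equation}
\log f_i^k=\log c_i^k+\gamma_i\log|z|^2-(A\bar v^k)_i+\Psi_i^k, \label{4.7}
\end{equation}
where $\bar v_j^k$ is the potential of $m_j^k$ restricted to $B_1$, and $\Psi_i^k$ is bounded in $C^1(B_{1/2})$. The functions $\log(4\pi f_i^k)-\Psi_i^k$ solve \eqref{1.1} on $B_{1/2}$ with coefficients $e^{\Psi_i^k}$. These converge uniformly along a subsequence, so Theorem \ref{t1} gives $\sigma\in\mathcal S_\gamma$. The same holds at every atom, and in particular $m$ has finitely many atoms.

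Let $R=R_k$ be quiet with value $\sigma$. Let $\chi$ equal $1$ on $B_R$ and vanish outside $B_{2R}$, with $|z||\nabla\chi|\le C$. Integrating $\operatorname{div}(\chi f_i^kz)$ and using \eqref{2.5} and \eqref{4.7}, we get
\[
\int\chi(z)\Bigl(1+\gamma_i-\sum_ja_{ij}\int_{B_1}K(z,y)\,m_j^k(\mathrm dy)\Bigr)m_i^k(\mathrm dz)=o(1).
\]
As in the first step of Lemma \ref{l11}, the densities are $O(|y|^{-2})$ on $R/L\le|y|\le LR$. By \eqref{2.6}, the points $y\notin B_R$ contribute $o(1)$ to the inner integral, uniformly for $z\in B_{2R}$. The inner integral is bounded for $z\in B_{2R}\setminus B_R$, and that annulus has mass $o(1)$. So we may restrict both variables to $B_R$.

Multiplying by $d_i$, summing and symmetrizing, we obtain $\sum_id_i(1+\gamma_i)\sigma_i=\frac12Q(\sigma)$. Equivalently,
\[
\sum_id_i\sigma_i\bigl(1+\gamma_i+\nu_i(\sigma)\bigr)=0 .
\]
Hence $\nu_i(\sigma)<0$ for some $i$.

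For this $i$ we have $c_i^k\to0$. Otherwise \eqref{4.6} and Fatou's lemma would make $|z|^{2\gamma_i}e^{-(Av)_i}$ integrable near $p$, and Jensen's inequality on circles would give $\nu_i(\sigma)\ge0$. By \eqref{4.6} and \eqref{2.2}, the measures $m_i^k$ therefore tend to zero away from the atoms of $m$. So $\rho_i$ is $4\pi$ times the sum of the $i$th components of these atoms. This means that $\rho_i\in\Gamma_i$, contrary to the assumption.
\end{proof}

Together with the proof of Theorem \ref{t3} in Section 3, this establishes the three theorems of the introduction.

\end{document}
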